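\documentclass[a4paper,11pt]{amsart}
\usepackage{mathrsfs,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Cas}{Cas}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frc}{\mathfrak{c}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frh}{\mathfrak{h}}
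\newcommand{\frk}{\mathfrak{k}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\frw}{\mathfrak{w}}
\newcommand{\frz}{\mathfrak{z}}
\newcommand{\Iso}{\mathcal{I}}

\begin{document}

\title[Isospectral homogeneous manifolds]{On the compactness problem and the finiteness problem for isospectral homogeneous manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The closed Riemannian manifolds with a given Laplace spectrum are conjectured to form a compact set. We prove that the homogeneous ones do, in every dimension and with no assumption on the curvature or on the acting group. They form a finite union of compact semialgebraic families, and only finitely many of them are naturally reductive. In particular, every isospectral set of normal homogeneous spaces is finite. The proof refines the dimension datum of the isotropy group to a family of characteristic polynomials.
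\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Given a closed connected Riemannian manifold $M$, the spectrum of $M$ is the multiset of eigenvalues of its Laplace operator on functions. We call $M$ homogeneous if its isometry group is transitive. For a multiset $\Sigma$, let $\Iso(\Sigma)$ be the set of isometry classes of closed connected homogeneous manifolds with spectrum $\Sigma$.

Osgood, Phillips and Sarnak (\cite{OPS}) proved that the closed surfaces with a given spectrum form a compact set in the $C^\infty$ topology. The same is conjectured in every dimension (cf. \cite{Yu2}, Section 4). In higher dimensions, the theorems of \cite{Anderson}, \cite{BPP} and \cite{Zhou} start from an additional geometric bound, such as a bound on the curvature. Homogeneous metrics of a given volume satisfy no such bound. The \emph{compactness problem} for them is the following.

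\begin{question}\label{Q:compact}
Is $\Iso(\Sigma)$ compact in the $C^\infty$ topology? Does it contain only finitely many diffeomorphism types?
\end{question}

The set $\Iso(\Sigma)$ can be infinite: Schueth (\cite{Schueth}) and Proctor (\cite{Proctor}) constructed continuous isospectral families of left invariant metrics on compact Lie groups. Non-isometric isospectral pairs also occur among simply connected normal homogeneous spaces (\cite{Sutton}), and they need not be homeomorphic (\cite{AYY}). For such spaces one asks the \emph{finiteness problem}.

\begin{question}\label{Q:finite}
Does $\Iso(\Sigma)$ contain only finitely many normal homogeneous spaces, or more generally only finitely many naturally reductive spaces?
\end{question}

Several cases of Question \ref{Q:finite} are known. Kneser proved finiteness for flat tori (cf. \cite{Wolpert}). Gordon and Sutton (\cite{GS}) proved it for compact symmetric spaces. They also showed that a naturally reductive metric on a simple Lie group is spectrally isolated among such metrics. Gordon, Schueth and Sutton (\cite{GSS}) showed that bi-invariant metrics are spectrally isolated among left invariant ones. The closest earlier results are due to Yu. He proved finiteness for the quotients $G/H$ of a fixed compact group with a fixed bi-invariant metric (\cite{Yu2}, Theorem 4.1). For a fixed semisimple $G$ and a varying bi-invariant metric, he proved that only finitely many conjugacy classes of subgroups $H$ occur (\cite{Yu2}, Theorem 4.2).

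In this paper we answer both questions affirmatively. The method has a parallel in the theory of dimension data. The dimension datum of a closed subgroup $H$ of a compact group $G$ is the function $\mathscr{D}_H(V)=\dim V^H$ on irreducible representations. It determines the spectrum of every normal metric on $G/H$. Following Larsen and Pink (\cite{LP}), Yu (\cite{Yu1}) compares dimension data in two steps. A dimension count separates subgroups of different sizes, and what remains is turned into identities among polynomials.

For a general invariant metric the dimension datum is too coarse. We replace the number $\dim V^H$ by the characteristic polynomial of the Laplacian on $V^H$, which has that number as its degree, and our argument also involves a dimension count and polynomial identities. Along an isospectral sequence, the roots of these polynomials which stay bounded are eventually constant. By the Hilbert basis theorem, a single member of the sequence then has all of these roots, for all $V$ at once. This use of the Noetherian property resembles that of Buser and Courtois (\cite{BC}) for Riemann surfaces. A dimension count shows that nothing collapses, and a count of eigenvalues shows that no root escapes to infinity. When $G$ has a positive-dimensional center, the polynomials acquire further variables, and we use the way they factor.

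The first two theorems follow from Propositions \ref{P:main}, \ref{P:fix rho} and \ref{P:datum}.

\begin{theorem}\label{T:compact}
For every $\Sigma$, the set $\Iso(\Sigma)$ is compact in the $C^\infty$ topology and contains only finitely many diffeomorphism types.
\end{theorem}

\begin{theorem}\label{T:structure}
For every $\Sigma$, there are finitely many compact homogeneous spaces $G_j/H_j$, and a compact semialgebraic set $Z_j$ of $G_j$-invariant metrics on each, such that $\Iso(\Sigma)$ consists of the isometry classes of the members of the sets $Z_j$. Consequently, either $\Iso(\Sigma)$ is finite, or two non-isometric members of it are joined by a continuous isospectral deformation of invariant metrics.
\end{theorem}

The third theorem allows the group, the subgroup and the metric all to vary.

\begin{theorem}\label{T:finite}
For every $\Sigma$, the set $\Iso(\Sigma)$ contains only finitely many naturally reductive spaces. In particular it contains only finitely many normal homogeneous spaces.
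\end{theorem}

The compactness conjecture for inhomogeneous manifolds is not settled here, and our bounds are not effective.

The paper is arranged as follows. In Section \ref{S:presentation} we describe a homogeneous manifold by algebraic data, and in Section \ref{S:spectrum} we express its spectrum through them. In Section \ref{S:limits} we pass to the limit along an isospectral sequence. Section \ref{S:collapse} excludes collapsing. In Section \ref{S:factor} we factor the characteristic polynomials, and in Section \ref{S:bounds} we deduce bounds for the metric. Section \ref{S:sets} proves Theorems \ref{T:compact} and \ref{T:structure}, and Section \ref{S:natred} proves Theorem \ref{T:finite}.

\smallskip

\noindent{\it Notation and conventions.}
\begin{enumerate}
\item Manifolds are closed and connected. A set of isometry classes is compact in the $C^\infty$ topology if every sequence in it has a subsequence which, after pulling back by diffeomorphisms, converges smoothly to a member of the set.
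\item We fix the spectrum $\Sigma$ of a manifold of dimension $n\geq1$. Let $N(R)$ be the number of its elements in $[0,R]$, and let $\Theta(t)=\sum_{\lambda\in\Sigma}e^{-t\lambda}$. By Weyl's law, $N(R)$ is asymptotic to a positive multiple of $R^{n/2}$, and all manifolds with spectrum $\Sigma$ have the same dimension and volume.
\item $S$ denotes a compact, connected, simply connected Lie group, possibly trivial. Its Lie algebra $\frs$ carries the negative of the Killing form. We write $\widehat S$ for the set of irreducible unitary representations $(\pi,V)$, and $\Cas(V)\geq0$ for the Casimir eigenvalue. Only finitely many $V$ have dimension below a given bound.
\item For a closed subgroup $K\subset S$, let $\frp$ be the orthogonal complement of $\frk$ in $\frs$, and let $W=N_S(K)/K$. We identify $\Lie W$ with $\frw=\frp^K$. The group $W$ acts on $\frw$, on $(\Sym^2\frp)^K$ and on each $V^K$.
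\item For an integer $b\geq0$, put $\Gamma=(2\pi\bbZ)^b\subset\bbR^b$. For a symmetric $b\times b$ matrix $Q$, write $Q(\xi,\xi')=\sum Q_{aa'}\xi_a\xi'_{a'}$ and $Q(\xi)=Q(\xi,\xi)$. The entries of $\xi$ and $\xi'$ may also be operators or vectors.
\end{enumerate}

\section{Presentations of a homogeneous manifold}\label{S:presentation}

In this section we write a homogeneous manifold as a bundle over a flat torus whose fibers are the orbits of a semisimple group. We then normalize this description.

\begin{definition}\label{D:presentation}
A \emph{presentation} is a tuple $(S,K,\rho,A,Q,\eta)$, where
\begin{enumerate}
\item $K\subset S$ is a closed subgroup and $\rho:\Gamma\to W$ is a homomorphism;
\item $A\in(\Sym^2\frp)^K$ is positive definite, and $Q$ is a positive definite symmetric $b\times b$ matrix;
\item $\eta=(\eta_1,\dots,\eta_b)\in\frw^b$;
\item $A$ and all $\eta_a$ are fixed by $\rho(\Gamma)$.
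\end{enumerate}
It defines the manifold $M=(S/K\times\bbR^b)/\Gamma$, where $\gamma\in\Gamma$ acts by $(sK,y)\mapsto(s\rho(\gamma)K,y+\gamma)$. We give $M$ the $(S\times\bbR^b)$-invariant metric whose dual at the base point is
\[A+\sum_{a,a'}Q_{aa'}\,(\eta_a+\partial_a)\otimes(\eta_{a'}+\partial_{a'})\ \in\ \Sym^2(\frp\oplus\bbR^b).\]
\end{definition}

With $\vol(S/K)$ taken for the normal metric, we have
\begin{equation}\label{Eq:volume}
\vol M=(2\pi)^b\vol(S/K)\,(\det A\cdot\det Q)^{-1/2}.
\end{equation}

\begin{proposition}\label{P:existence}
Let $G$ be a connected Lie group of isometries acting transitively on $M$. Then $M$ has a presentation with $\frs=[\frg,\frg]$ and with $\bbR^b$ a subspace of the center of $\frg$. In particular $\dim S\leq\frac12\dim M\,(\dim M+1)$.
\end{proposition}

\begin{proof}
Since $\frg$ lies in the Lie algebra of a compact group, it is the sum of the compact semisimple algebra $\frs$ and its center $\frz$. Fix $o\in M$. Choose a subspace $\frz_1\subset\frz$ that maps isomorphically onto a complement of $T_o(S\cdot o)$ in $T_oM$. The orbit of $o$ under $S\times\frz_1$ is open. It contains a ball of fixed radius about each of its points, so it is all of $M$.

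Let $H$ be the stabilizer of $o$ in $S\times\frz_1$, and let $K=H\cap S$. Then $K$ is open and normal in $H$. The projection of $H$ to $\frz_1$ is countable and cocompact, and it is closed because $S$ is compact. So it is a lattice, and we choose coordinates in which it is $\Gamma$. For $(s,\gamma)\in H$ put $\rho(\gamma)=sK$.

The metric at $o$ is an $H$-invariant inner product on $\frp\oplus\bbR^b$. Let $A$ be the dual of its restriction to $\frp$. The orthogonal complement of $\frp$ has a basis of the form $\eta_a+\partial_a$ with $\eta_a\in\frp$. Let $Q$ be the inverse of the Gram matrix of this basis. As $H$ acts trivially on $\bbR^b$, it fixes $A$ and each $\eta_a$.
\end{proof}

The isometry class of $M$ does not change if we conjugate $(K,\rho,A,\eta)$ by an element of $S$, or change the basis of $\Gamma$. There is a third such operation.

\begin{lemma}\label{L:twist}
Let $\sigma_1,\dots,\sigma_b\in\frw$ be commuting elements fixed by $\rho(\Gamma)$, whose one-parameter groups fix $A$ and $\eta$. Put $\sigma(y)=\sum y_a\sigma_a$. Replacing $\rho(\gamma)$ by $\rho(\gamma)\exp\sigma(\gamma)$ and $\eta$ by $\eta+\sigma$ gives a presentation of an isometric manifold.
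\end{lemma}

\begin{proof}
The map $(sK,y)\mapsto(s\exp\sigma(y)K,y)$ intertwines the two actions of $\Gamma$. Its differential preserves $A$ and each $\eta_a$, and it sends $\partial_a$ to $\partial_a+\sigma_a$.
\end{proof}

We call this operation \emph{twisting} by $\sigma$. By Minkowski's reduction theory, there is a constant $c_b>0$ such that every positive definite $Q$ satisfies
\begin{equation}\label{Eq:reduced}
Q(\xi)\geq c_b\sum_aQ_{aa}\xi_a^2\qquad(\xi\in\bbR^b)
\end{equation}
in a suitable basis of $\bbZ^b$.

\begin{definition}\label{D:reduced}
Let $\frc\subset\frw$ be the Lie algebra of the subgroup of $W$ which fixes $A$ and $\eta$ and centralizes $\rho(\Gamma)$. A presentation is \emph{reduced} if \eqref{Eq:reduced} holds and every $\eta_a$ is orthogonal to $\frc$.
\end{definition}

\begin{proposition}\label{P:reduced}
Every presentation can be made reduced by twisting and by a change of basis of $\Gamma$.
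\end{proposition}

\begin{proof}
Choose the basis so that \eqref{Eq:reduced} holds. Let $-\sigma_a$ be the orthogonal projection of $\eta_a$ to $\frc$. Since $\frc$ commutes with $\eta_a$, the element $\sigma_a$ is central in $\frc$, so we may twist by $\sigma$. This leaves $Q$ unchanged, and the new algebra $\frc'$ contains $\frc$. If $\frc'=\frc$, the new presentation is reduced. Otherwise we repeat. The process stops because $\dim\frc$ increases.
\end{proof}

\section{The spectrum in terms of representations}\label{S:spectrum}

In this section we fix a presentation, decompose its Laplacian into Hermitian matrices, and record four estimates for them.

\begin{definition}\label{D:operators}
Write $A=\sum_jX_j\otimes X_j$ with $X_j\in\frp$. For $V\in\widehat S$ and $\xi\in\bbR^b$, define Hermitian operators on $V^K$ by
\[F_V=-\sum_j\pi(X_j)^2,\qquad E_a=-i\,\pi(\eta_a),\qquad D_V(\xi)=F_V+Q(\xi+E).\]
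Put $P_V(x,\xi)=\det(x-D_V(\xi))$ and
\[V^K_\xi=\{v\in V^K\mid\pi(\rho(\gamma))v=e^{-i\xi\cdot\gamma}v\ \text{ for all }\gamma\in\Gamma\}.\]
\end{definition}

The polynomial $P_V$ has real coefficients and is monic in $x$ of degree $\mathscr D_K(V)$. The space $V^K_\xi$ depends only on $\xi$ modulo $\bbZ^b$. The nonzero spaces $V_\xi^K$ give an orthogonal decomposition of $V^K$, which is preserved by $F_V$ and all $E_a$.

\begin{proposition}\label{P:spectrum}
The spectrum of $M$ is the union, over $V\in\widehat S$ and $\xi\in\bbR^b$, of the eigenvalues of $D_V(\xi)$ on $V_\xi^K$, each repeated $\dim V$ times.
\end{proposition}

\begin{proof}
By the Peter--Weyl theorem and Fourier series, the functions $\langle\pi(s)v,w\rangle e^{i\xi\cdot y}$ with $v\in V_\xi^K$ and $w\in V$ span a dense subspace of $L^2(M)$. Since $S\times\bbR^b$ is unimodular, the Laplacian is $-\sum X_j^2-Q(\eta+\partial)$, in terms of left invariant vector fields. It replaces $v$ by $D_V(\xi)v$.
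\end{proof}

We say that these eigenvalues have the \emph{label} $\xi$. Let $\ell(\xi)$ be the square root of the least eigenvalue with label $\xi$, and put $\ell(\xi)=\infty$ if there is none.

\begin{lemma}\label{L:estimates}
\begin{enumerate}
\item There is $c>0$, depending only on the presentation, such that $D_V(\xi)\geq c\,(\Cas(V)+|\xi|^2)$ for all $V$ and $\xi$.
\item Let $\mu_1(\xi)\leq\mu_2(\xi)\leq\cdots$ be the eigenvalues of $D_V(\xi)$ on a fixed space $V^K_\theta$. Then $|\mu_j(\xi)^{1/2}-\mu_j(\xi')^{1/2}|\leq Q(\xi-\xi')^{1/2}$.
\item $\ell(-\xi)=\ell(\xi)$ and $\ell(\xi+\xi')\leq\ell(\xi)+\ell(\xi')$.
\item For $t>0$,
\[\sum_{\xi}\tr\big(e^{-tD_V(\xi)}\mid V_\xi^K\big)\leq\mathscr D_K(V)\sum_{\zeta\in\bbZ^b}e^{-tQ(\zeta)}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $Q=\sum_lu_l\otimes u_l$. Let $B(\xi)v$ be the tuple of the vectors $\pi(X_j)v$ and $u_l\cdot(\xi+E)v$. Then $\langle D_V(\xi)v,v\rangle=\|B(\xi)v\|^2$.

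The dual metric is at least a positive multiple of the standard one on $\frp\oplus\bbR^b$, and $\frk$ annihilates $V^K$. This gives (1). The operator $B(\xi)-B(\xi')$ has norm $Q(\xi-\xi')^{1/2}$, so the min-max principle gives (2).

The first part of (3) follows by complex conjugation. For the second, take unit eigenvectors $v\in V^K_\xi$ and $v'\in (V')^K_{\xi'}$. Then $v\otimes v'\in(V\otimes V')^K_{\xi+\xi'}$ and
\[B(\xi+\xi')(v\otimes v')=B(\xi)v\otimes v'+v\otimes B(\xi')v'.\]
Apply the triangle inequality, and decompose $V\otimes V'$ into irreducible summands.

The left side of (4) is the heat trace of $\nabla^*\nabla+F_V$ on a Hermitian bundle of rank $\dim V^K$ over the flat torus $\bbR^b/\Gamma$. Here $\nabla=d+\pi(\eta)$ is a unitary connection and $F_V\geq0$. On a closed manifold, the heat trace of a connection Laplacian is at most the rank times the scalar heat trace (\cite{HSU}). This gives (4).
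\end{proof}

\section{Limits of dimension data}\label{S:limits}

In this section we set up the proof of the following proposition. The proof ends in Section \ref{S:bounds}.

\begin{proposition}\label{P:main}
Let $(S_k,K_k,\rho_k,A_k,Q_k,\eta_k)$, $k\geq1$, be reduced presentations of manifolds with spectrum $\Sigma$, with $\dim S_k$ bounded. After passing to a subsequence and conjugating, $S_k$, $K_k$ and $Q_k$ are independent of $k$, the $\eta_k$ converge, and the $A_k$ converge to a positive definite tensor.
\end{proposition}

The first lemma is a compactness property of dimension data (cf. \cite{AYY} and \cite{Yu2}).

\begin{lemma}\label{L:subgroups}
Let $L_k$ be closed subgroups of a compact Lie group. After passing to a subsequence and conjugating, they are contained in a closed subgroup $L$ and converge to it in the Hausdorff metric. For each finite-dimensional representation $V$ we then have $V^{L_k}=V^L$ for large $k$.
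\end{lemma}

\begin{proof}
A subsequence converges to a closed subgroup $L$. By the theorem of Montgomery and Zippin (\cite{MZ}), for large $k$ the group $L_k$ is conjugated into $L$ by elements which tend to $1$. Now $V^L\subset V^{L_k}$. If equality failed infinitely often, there would be unit vectors in $V^{L_k}$ orthogonal to $V^L$. A limit of them would be both $L$-fixed and orthogonal to $V^L$, which is impossible.
\end{proof}

Passing to a subsequence, we assume that $S_k=S$, that $b$ is constant, and that $K_k\subset K$ converge to $K$ as in Lemma \ref{L:subgroups}. Applying the lemma to $\frs$ and $\Sym^2\frs$, we may also assume that all $A_k$ and $\eta_k$ are $K$-invariant. So the operators $D_{V,k}(\xi)$ of the $k$-th presentation preserve $V^K\subset V^{K_k}$ for every $V$. From now on $P_{V,k}$ denotes the characteristic polynomial on $V^K$.

To avoid repeated choices of subsequences, fix a non-principal ultrafilter on the indices. ``Almost all $k$'' refers to this ultrafilter, and so do limits and boundedness. Let $\bbF\supset\bbR$ be the ordered field of real sequences modulo equality for almost all $k$. We write $\xi(k)$ for a sequence representing $\xi\in\bbF^b$. Since $\Sigma$ has finitely many elements below any bound, we have:
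\begin{equation}\label{Eq:constant}
\text{a bounded sequence in $\Sigma$ is constant for almost all $k$.}
\end{equation}

\begin{definition}\label{D:labels}
For $V\in\widehat S$, $\xi\in\bbF^b$ and $\lambda\in\bbR$, let $m(V,\xi,\lambda)$ be the multiplicity which $\lambda$ has, for almost all $k$, as an eigenvalue of $D_{V,k}(\xi(k))$ on $V^{K_k}_{\xi(k)}$. Let $\Lambda$ be the set of $\xi\in\bbF^b$ such that $m(V,\xi,\lambda)>0$ for some $V$ and $\lambda$.
\end{definition}

\begin{lemma}\label{L:labels}
\begin{enumerate}
\item The multiplicity of $\lambda$ in $\Sigma$ equals
\[\sum_{V,\xi}\dim V\cdot m(V,\xi,\lambda).\]
\item $\Lambda$ is a subgroup of $\bbF^b$, and $\Lambda\otimes\bbQ$ has dimension at most $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $k$, list with repetitions the pairs $(V,\xi)$ that contribute $\lambda$ in Proposition \ref{P:spectrum}. The length of the list and the dimensions of its representations are at most the multiplicity of $\lambda$. So the list of representations is the same for almost all $k$, and the labels define elements of $\bbF^b$. This proves (1).

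By the same finiteness and \eqref{Eq:constant}, $\xi\in\Lambda$ if and only if $\ell_k(\xi(k))$ is bounded. Let $\ell(\xi)$ denote its limit. By Lemma \ref{L:estimates}(3), $\Lambda$ is a group and $\ell$ is symmetric and subadditive on it. By (1), at most $N(R^2)=O(R^n)$ elements have $\ell\leq R$. On the other hand, $r$ independent elements give at least a constant times $R^r$ elements with $\ell\leq R$. So $r\leq n$.
\end{proof}

Choose a basis $\xi^1,\dots,\xi^r\in\Lambda$ of $\Lambda\otimes\bbQ$, and a representing sequence for each $\xi^j$. From now on we represent $\xi=\sum q_j\xi^j\in\Lambda$, where $q_j\in\bbQ$, by $\xi(k)=\sum q_j\xi^j(k)$. Put
\[z_k=\big(A_k,Q_k,\eta_k,\xi^1(k),\dots,\xi^r(k)\big).\]
This is a point of the finite-dimensional space
\[(\Sym^2\frs)^K\times\Sym^2\bbR^b\times(\frs^K)^b\times(\bbR^b)^r.\]
The coefficients of $P_{V,k}$, and the vector $\xi(k)$ for each $\xi\in\Lambda$, are values at $z_k$ of polynomials that do not depend on $k$.

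\begin{lemma}\label{L:transfer}
There is a set $I$ containing almost all $k$ with the following property. Every real polynomial that vanishes at $z_k$ for almost all $k$ vanishes at $z_k$ for all $k\in I$.
\end{lemma}

\begin{proof}
These polynomials form an ideal, which has finitely many generators by the Hilbert basis theorem. Let $I$ be the set of $k$ for which all the generators vanish at $z_k$.
\end{proof}

\section{Absence of collapsing}\label{S:collapse}

In this section we show by a dimension count that neither the isotropy group nor the flat torus degenerates. Convergence of the spectra alone would not suffice for this.

\begin{example}\label{E:collapse}
Let $X_1,X_2,X_3$ be a standard basis of $\mathfrak{su}(2)$. On $\mathrm{SU}(2)\times S^1$, take the metric with Laplacian $-X_1^2-X_2^2-\varepsilon^2X_3^2-\varepsilon^{-2}\partial^2$. Its volume does not depend on $\varepsilon$, and the circle collapses as $\varepsilon\to0$. The spectrum converges to that of $-X_1^2-X_2^2$ on $\mathrm{SU}(2)$. The counting function of this operator has order $R^2$, like that of a four-dimensional manifold.
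\end{example}

\begin{proposition}\label{P:collapse}
For almost all $k$, we have $K_k=K$, and $Q_k$ equals a fixed matrix $Q$.
\end{proposition}

\begin{proof}
Fix $k_0\in I$. Suppose $m(V,\xi,\lambda)>0$. Since $V^{K_k}=V^K$ for large $k$, we have $P_{V,k}(\lambda,\xi(k))=0$ for almost all $k$. This is a polynomial equation in $z_k$, so it holds for $k=k_0$ by Lemma \ref{L:transfer}. Lemma \ref{L:estimates}(1), applied to the presentation with index $k_0$, gives
\begin{equation}\label{Eq:elliptic}
m(V,\xi,\lambda)>0\ \Longrightarrow\ \lambda\geq c\Cas(V),
\end{equation}
with $c>0$ independent of $V$, $\xi$ and $\lambda$.

Taking $V$ trivial shows that $Q_k(\zeta)\in\Sigma$ for all $\zeta\in\bbZ^b$. So the diagonal entries of $Q_k$ are at least the first positive element of $\Sigma$. Let $b_0$ be the number of diagonal entries that are bounded. By \eqref{Eq:reduced}, there is a constant $C$ such that
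\[\lim_k\sum_{\zeta\in\bbZ^b}e^{-Q_k(\zeta)/R}\leq CR^{b_0/2}\qquad(R\geq1).\]
Lemma \ref{L:estimates}(4) with $t=1/R$ then gives, for every $V$,
\[\sum_{\xi}\sum_{\lambda\leq R}m(V,\xi,\lambda)\leq eC\,\mathscr D_K(V)\,R^{b_0/2}.\]
Combine this with Lemma \ref{L:labels}(1), with \eqref{Eq:elliptic}, and with Weyl's law for the normal metric on $S/K$. We get
\[N(R)\leq eCR^{b_0/2}\sum_{\Cas(V)\leq R/c}\dim V\cdot\mathscr D_K(V)=O\big(R^{(b_0+\dim S/K)/2}\big).\]
Therefore $n\leq b_0+\dim S/K\leq b+\dim S/K_k=n$.

It follows that $b_0=b$ and $\dim K_k=\dim K$. So $K_k$ contains the identity component of $K$. For large $k$ it meets every component of $K$, and hence equals $K$. Finally, $Q_k$ is bounded and is determined by finitely many of the values $Q_k(\zeta)\in\Sigma$. By \eqref{Eq:constant} it is constant for almost all $k$.
\end{proof}

We shrink $I$ so that $K_k=K$ and $Q_k=Q$ for all $k\in I$. Note that now $\bbZ^b\subset\Lambda$.

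\section{Factorization of the characteristic polynomials}\label{S:factor}

In this section we show that $P_{V,k}$ is a product of translates of polynomials that do not depend on $k$. Choose a representative $\xi_\alpha\in\Lambda$ of each coset $\alpha\in\Lambda/\bbZ^b$.

\begin{lemma}\label{L:polynomial}
For each $V$ and $\alpha$ there is a real polynomial $p_{V,\alpha}(x,\zeta)$, monic in $x$, with the following properties.
\begin{enumerate}
\item For $\zeta\in\bbZ^b$ we have $p_{V,\alpha}(x,\zeta)=\prod_\lambda(x-\lambda)^{m(V,\xi_\alpha+\zeta,\lambda)}$.
\item For almost all $k$, the polynomial $p_{V,\alpha}(x,\xi-\xi_\alpha(k))$ divides the characteristic polynomial of $D_{V,k}(\xi)$ on $V^K_{\xi_\alpha(k)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The characteristic polynomials of $D_{V,k}(\xi_\alpha(k)+\zeta)$ on $V^K_{\xi_\alpha(k)}$ define a polynomial $f(x,\zeta)\in\bbF[x,\zeta]$, monic in $x$. For $\zeta\in\bbR^b$, let $\mu_1(\zeta)\leq\mu_2(\zeta)\leq\cdots$ be its roots in $\bbF$. Suppose that exactly $d$ of them are bounded when $\zeta=0$. By Lemma \ref{L:estimates}(2), the same holds for every real $\zeta$, and $\mu_j(\zeta)/\mu_j(0)$ has limit $1$ for $j>d$.

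Divide $f$ by $\prod_{j>d}(-\mu_j(0))$. At each real point $(x,\zeta)$, the quotient is bounded and has limit
\[p_{V,\alpha}(x,\zeta):=\prod_{j\leq d}\big(x-\lim\mu_j(\zeta)\big).\]
By interpolation the coefficients of the quotient are bounded. Hence $p_{V,\alpha}$ is a real polynomial in $(x,\zeta)$, monic of degree $d$ in $x$.

If $\zeta\in\bbZ^b$, the roots $\mu_j(\zeta)$ are represented by sequences in $\Sigma$. By \eqref{Eq:constant} the bounded ones equal their limits. This gives (1). It also shows that the remainder of $f$ on division by $p_{V,\alpha}$, as polynomials in $x$, vanishes for all $\zeta\in\bbZ^b$. The remainder is a polynomial in $\zeta$, so it is zero. This gives (2).
\end{proof}

\begin{lemma}\label{L:divides}
For each $V$, only finitely many $p_{V,\alpha}$ differ from $1$. For all $k\in I$ and all $V$, the product $\prod_\alpha p_{V,\alpha}(x,\xi-\xi_\alpha(k))$ divides $P_{V,k}(x,\xi)$.
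\end{lemma}

\begin{proof}
Take distinct cosets $\alpha,\beta$ with $p_{V,\alpha}\neq1$ and $p_{V,\beta}\neq1$. The spaces $V^K_{\xi_\alpha(k)}$ and $V^K_{\xi_\beta(k)}$ are either orthogonal for almost all $k$ or equal for almost all $k$.

Suppose they are equal. Then $\zeta_k=\xi_\alpha(k)-\xi_\beta(k)$ lies in $\bbZ^b$, and it is unbounded because $\alpha\neq\beta$. By Lemmas \ref{L:labels}(1) and \ref{L:polynomial}(1), the least root of $p_{V,\beta}(x,\zeta)$ tends to infinity as $\zeta$ tends to infinity in $\bbZ^b$. So for almost all $k$, the polynomials $p_{V,\alpha}(x,0)$ and $p_{V,\beta}(x,\zeta_k)$ have no common root. Thus $p_{V,\alpha}(x,\xi-\xi_\alpha(k))$ and $p_{V,\beta}(x,\xi-\xi_\beta(k))$ have no common root at $\xi=\xi_\alpha(k)$. Being monic in $x$, they are coprime.

By Lemma \ref{L:polynomial}(2), the product over any finite set of cosets therefore divides $P_{V,k}$ for almost all $k$. Comparing degrees proves the first assertion. Divisibility by the full product, which is monic in $x$, amounts to polynomial equations in $z_k$. So the second assertion follows from Lemma \ref{L:transfer}.
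\end{proof}

For a given $k\in I$ and most $V$, we do not know that $\xi_\alpha(k)$ is a label of the $k$-th manifold. The next lemma makes this irrelevant. Fix a presentation and $t>0$. For a factor $p(x,\xi)$ of $P_V$ that is monic in $x$, let $T_p(\xi)$ be the sum of $e^{-tx}$ over its roots. Put
\[J_V(t)=\int_{\bbR^b}\tr e^{-tD_V(\xi)}\,d\xi,\qquad\epsilon(t)=\sum_{0\neq\gamma\in\Gamma}e^{-Q^{-1}(\gamma)/4t}.\]

\begin{lemma}\label{L:Poisson}
Let $p_1,\dots,p_s$ be monic in $x$, with $p_1\cdots p_s$ dividing $P_V$. For any $\theta_1,\dots,\theta_s\in\bbR^b$,
\[\Big|\sum_j\sum_{\zeta\in\bbZ^b}T_{p_j}(\theta_j+\zeta)-\sum_j\int_{\bbR^b}T_{p_j}(\xi)\,d\xi\Big|\leq\epsilon(t)J_V(t).\]
\end{lemma}

\begin{proof}
Each $T_{p_j}$ is an entire function of $\xi$. For real $\xi$ and $u$, the Hermitian part of $D_V(\xi+iu)$ is $D_V(\xi)-Q(u)$. Choose an orthonormal basis in which $D_V(\xi+iu)$ is triangular. The real parts of its eigenvalues are then the diagonal entries of the Hermitian part. By convexity of the exponential function,
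\[\sum_j|T_{p_j}(\xi+iu)|\leq e^{tQ(u)}\tr e^{-tD_V(\xi)}.\]
The right side has Gaussian decay in $\xi$, by Lemma \ref{L:estimates}(1). So in the Fourier transform $\widehat T_{p_j}(\gamma)=\int T_{p_j}(\xi)e^{-i\xi\cdot\gamma}d\xi$ we may shift the contour by $iu$, with $u=-Q^{-1}\gamma/2t$. This yields
\[\sum_j|\widehat T_{p_j}(\gamma)|\leq e^{-Q^{-1}(\gamma)/4t}J_V(t).\]
The Poisson summation formula finishes the proof.
\end{proof}

\begin{proposition}\label{P:factor}
For all $k\in I$ and all $V\in\widehat S$,
\begin{equation}\label{Eq:factor}
P_{V,k}(x,\xi)=\prod_\alpha p_{V,\alpha}(x,\xi-\xi_\alpha(k)).
\end{equation}
\end{proposition}

\begin{proof}
Fix $k\in I$ and work with the $k$-th presentation. Let $r_V$ be the quotient of the left side of \eqref{Eq:factor} by the right side. Put
\[J(t)=\sum_V\dim V\cdot J_V(t),\qquad J'(t)=\sum_V\dim V\int_{\bbR^b}T_{r_V}(\xi)\,d\xi.\]
Lemma \ref{L:estimates}(1) gives $J(t)=O(t^{-n/2})$ as $t\to0$.

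We apply Lemma \ref{L:Poisson} twice, each time multiplying by $\dim V$ and summing over $V$. First use the factorization of $P_{V,k}$ given by the spaces $V_\theta^K$, with shifts $\theta$. The $k$-th manifold has spectrum $\Sigma$, so Proposition \ref{P:spectrum} gives
\[|\Theta-J|\leq\epsilon J.\]
Next use the factors of Lemma \ref{L:divides}, with shifts $\xi_\alpha(k)$. Lemmas \ref{L:labels}(1) and \ref{L:polynomial}(1) give
\[|\Theta-(J-J')|\leq\epsilon J.\]
Hence $J'(t)\leq2\epsilon(t)J(t)$, which tends to $0$ as $t\to0$. But the roots of $r_V$ are non-negative for real $\xi$, so $J'$ is a non-negative, non-increasing function of $t$. Therefore $J'=0$, and every $r_V$ equals $1$.
\end{proof}

\section{Bounds for the metric}\label{S:bounds}

In this section we deduce from \eqref{Eq:factor} that $\eta_k$ and $A_k$ are bounded. We need a lemma in the spirit of the theorem of Motzkin and Taussky on Hermitian pencils (\cite{MT}).

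\begin{lemma}\label{L:pencil}
Let $D$ and $X$ be Hermitian matrices. Suppose the $d$ largest eigenvalues of $X$ are strictly greater than the others, and let $\Pi$ be the corresponding spectral projection. If the sum $\phi(s)$ of the $d$ largest eigenvalues of $D+sX$ is a polynomial in $s$ for large $s$, then $\Pi$ commutes with $D$.
\end{lemma}

\begin{proof}
First order perturbation theory at $X$ gives $\phi(s)-\tr\Pi(D+sX)=O(1/s)$. The left side is a polynomial for large $s$, so it vanishes. Thus $\Pi$ attains the maximum in Ky Fan's principle, and it is a spectral projection of $D+sX$. It commutes with $X$, and hence with $D$.
\end{proof}

The linear maps
\[\frp\longrightarrow\prod_V\Hom(V^K,V),\ X\mapsto\pi(X),\qquad(\Sym^2\frp)^K\longrightarrow\prod_V\End(V^K),\ A\mapsto F_V,\]
are injective, because matrix coefficients are dense in $C^\infty(S/K)$. Fix a finite set $\mathcal V\subset\widehat S$ such that both remain injective when $V$ runs only over $\mathcal V$.

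Let $V\in\mathcal V$ and $k\in I$, and put
\[\tilde p_\alpha(x,\xi)=p_{V,\alpha}\big(x+Q(\xi),\,\xi-\xi_\alpha(k)\big).\]
Since $D_V(\xi)=D_V(0)+2Q(\xi,E)+Q(\xi)$, Equation \eqref{Eq:factor} becomes
\begin{equation}\label{Eq:linear}
\det\big(x-D_{V,k}(0)-2Q(\xi,E)\big)=\prod_\alpha\tilde p_\alpha(x,\xi).
\end{equation}
The total degree of the left side equals its degree in $x$. So the same holds for each $\tilde p_\alpha$. Now $\tilde p_\alpha$ is obtained from $p_{V,\alpha}(x+Q(\zeta),\zeta)$ by the invertible affine substitution
\[x\mapsto x+2Q(\xi,\xi_\alpha(k))-Q(\xi_\alpha(k)),\qquad\zeta=\xi-\xi_\alpha(k).\]
Let $h_\alpha(x,\zeta)$ be the homogeneous part of top degree of $p_{V,\alpha}(x+Q(\zeta),\zeta)$. It does not depend on $k$. Taking the parts of top degree in \eqref{Eq:linear}, we get for every $u\in\bbR^b$
\begin{equation}\label{Eq:top}
\det\big(x-2Q(u,E)\big)=\prod_\alpha h_\alpha\big(x+2Q(u,\xi_\alpha(k)),\,u\big).
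\end{equation}
So the eigenvalues of $2Q(u,E)$ fall into groups indexed by $\alpha$, and the diameter of each group does not depend on $k$.

\begin{proposition}\label{P:eta}
The sequence $\eta_k$ is bounded.
\end{proposition}

\begin{proof}
Suppose not. Then for some $u\in\bbR^b$ the sequence $X_k=Q(u,\eta_k)\in\frw$ is unbounded. Conjugating by elements of $W$, we may assume that all $X_k$ lie in one maximal abelian subalgebra of $\frw$. This does not affect \eqref{Eq:factor}, and the presentations stay reduced. Let $Y=\lim X_k/|X_k|$.

Fix $V\in\mathcal V$. On $V^K$, the operators $-i\pi(Y)$ and $Q(u,E)=-i\pi(X_k)$ are diagonal in one basis, which is independent of $k$. Let $\Pi$ be the spectral projection of $-i\pi(Y)$ for the eigenvalues above some threshold, with $\Pi\neq0,1$. The eigenvalues of $2Q(u,E)$ on the image of $\Pi$ exceed those on its kernel by a gap which tends to infinity. So for almost all $k$, each group of eigenvalues in \eqref{Eq:top} lies entirely on one side of the gap.

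Fix such a $k$. Let $f$ be the product of the $\tilde p_\alpha$ whose groups lie above the gap. Its degree in $x$ is the rank $d$ of $\Pi$. Fix $\xi\in\bbR^b$ and put $D=D_{V,k}(\xi)-Q(\xi)$. By \eqref{Eq:linear}, the eigenvalues of $D+2sQ(u,E)$ are the roots of the polynomials $\tilde p_\alpha(x,\xi+su)$. As $s\to\infty$, the roots of $\tilde p_\alpha(x,\xi+su)$, divided by $s$, converge to the group indexed by $\alpha$. So for large $s$ the $d$ largest eigenvalues are the roots of $f(x,\xi+su)$. Their sum is a polynomial in $s$. By Lemma \ref{L:pencil}, $\Pi$ commutes with $D_{V,k}(\xi)$.

This holds for all $\xi$. So $\Pi$ commutes with every $E_a$, and then with $F_V$. It also commutes with $\pi(\rho_k(\Gamma))$, because it is a spectral projection of $-i\pi(X_k)$ and $\rho_k(\Gamma)$ fixes $X_k$. Varying the threshold, we see that $\pi(Y)$ commutes on $V^K$ with all these operators, for every $V\in\mathcal V$ and almost all $k$.

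By the choice of $\mathcal V$, the group $\exp(\bbR Y)$ fixes $A_k$ and $\eta_k$ and centralizes $\rho_k(\Gamma)$. So $Y$ lies in the algebra $\frc$ of the $k$-th presentation. That presentation is reduced, so $Y$ is orthogonal to $X_k$. This contradicts the definition of $Y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:main}]
Let $V\in\mathcal V$. By Proposition \ref{P:eta} and \eqref{Eq:top}, $\xi_\alpha(k)$ is bounded whenever $p_{V,\alpha}\neq1$. By \eqref{Eq:factor}, $\tr D_{V,k}(0)$ is bounded. Since $0\leq F_V\leq D_V(0)$, the sum
\[\sum_{V\in\mathcal V}\tr F_V=\sum_j\sum_{V\in\mathcal V}\big\|\pi(X_j)|_{V^K}\big\|_{\mathrm{HS}}^2\]
is bounded, where $A_k=\sum X_j\otimes X_j$. By the choice of $\mathcal V$, this sum is at least a positive constant times $\tr A_k$. So $A_k$ is bounded. By \eqref{Eq:volume} and Proposition \ref{P:collapse}, $\det A_k$ is a positive constant for almost all $k$. All of this holds on an infinite set of indices, from which we extract the required subsequence.
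\end{proof}

\section{The structure of isospectral sets}\label{S:sets}

In this section we put the members of an isospectral sequence on one homogeneous space, and we prove Theorems \ref{T:compact} and \ref{T:structure}.

\begin{proposition}\label{P:fix rho}
Let $(S,K,\rho_k,A_k,Q,\eta_k)$ be presentations as in the conclusion of Proposition \ref{P:main}. Let $C_k\subset W$ be closed abelian subgroups which contain $\rho_k(\Gamma)$ and fix $A_k$ and $\eta_k$. After passing to a subsequence and conjugating by elements of $W$, all $C_k$ lie in one closed abelian subgroup $C$. After twisting by elements of $\Lie C$ and passing to a further subsequence, the manifolds are $(G/H,g_k)$. Here $G$ is a fixed compact connected Lie group, $H$ is a fixed closed subgroup, and the $g_k$ are invariant metrics converging to an invariant metric $g$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{L:subgroups} in $W$. The limit $C$ is abelian, and it fixes $A_k$ and $\eta_k$ for large $k$. Write $C$ as the product of a torus and a finite group. Along a subsequence, the component of $\rho_k$ in the finite group is a fixed homomorphism $\rho$. Hence $\rho_k(\gamma)=\rho(\gamma)\exp(-\sigma_k(\gamma))$ with $\sigma_k\in(\Lie C)^b$ bounded. Twisting by $\sigma_k$ replaces $\rho_k$ by $\rho$, and $\eta_k$ by the bounded sequence $\eta_k+\sigma_k$. The underlying manifold no longer depends on $k$, and the compact group $G=S\times(\bbR^b/\ker\rho)$ acts transitively on it. A subsequence of the metrics converges.
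\end{proof}

One may always take for $C_k$ the closure of $\rho_k(\Gamma)$.

Now let $H$ be a closed subgroup of a compact connected Lie group $G$. We identify an invariant metric $g$ on $G/H$ with its dual, a positive definite element of $(\Sym^2(\frg/\frh))^H$. For each irreducible representation $U$ of $G$, the Laplacian induces an operator on $U^H$, which depends linearly on this element.

\begin{definition}\label{D:datum}
The \emph{spectral datum} of $g$ assigns to $U$ the characteristic polynomial of this operator. Its degree is $\mathscr D_H(U)$. Let $Z(g)$ be the set of invariant metrics with the same spectral datum as $g$.
\end{definition}

\begin{proposition}\label{P:datum}
The set $Z(g)$ is compact and semialgebraic, and its members are isospectral. If $g_k\to g$ and every $g_k$ has spectrum $\Sigma$, then $g_k\in Z(g)$ for all large $k$.
\end{proposition}

\begin{proof}
The spectral datum determines the spectrum. Within the positive definite cone, $Z(g)$ is cut out by polynomial equations. By the Hilbert basis theorem, finitely many representations $U$ suffice to define it. As in the proof of Proposition \ref{P:main}, the traces on finitely many spaces $U^H$ bound the dual metric, and the volume fixes its determinant. (This use of traces goes back to \cite{GSS}.) So $Z(g)$ is compact.

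The eigenvalues of $g_k$ on each $U^H$ converge and lie in $\Sigma$, so they equal those of $g$ for large $k$. Apply this to the finitely many $U$ which define $Z(g)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T:compact} and \ref{T:structure}]
Consider all sets $Z(g)$ with $g$ of spectrum $\Sigma$, on all spaces $G/H$. Up to isomorphism there are countably many pairs $(G,H)$ (cf. \cite{Palais}, Section 1.7). On each, a set $Z(g)$ is specified by finitely many representations and finitely many polynomials with roots in $\Sigma$. So there are countably many such sets, say $Z_1,Z_2,\dots$.

Suppose that no finite number of them represents all of $\Iso(\Sigma)$. Choose $M_k\in\Iso(\Sigma)$ not represented in $Z_1\cup\dots\cup Z_k$. By Propositions \ref{P:existence} and \ref{P:reduced}, the $M_k$ have reduced presentations with $\dim S_k$ bounded. By Propositions \ref{P:main}, \ref{P:fix rho} and \ref{P:datum}, infinitely many $M_k$ are represented in a single $Z_j$. This is a contradiction, which proves the first assertion of Theorem \ref{T:structure}. The second follows because a semialgebraic set has finitely many path components.

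Convergence of invariant metrics on $G/H$ is $C^\infty$ convergence. So Theorem \ref{T:compact} follows from the compactness of the finitely many sets $Z_j$.
\end{proof}

\section{Naturally reductive spaces}\label{S:natred}

In this section we prove Theorem \ref{T:finite}. We use the following theorem of Kostant (\cite{Kostant}; cf. \cite{DZ}, Section 1). A naturally reductive space can be written as $G/H$, with $G$ a connected Lie group of isometries, so that $\frg$ carries a non-degenerate $\Ad(G)$-invariant symmetric bilinear form with two properties: the orthogonal space of $\frh$ is a complement of $\frh$, and the form restricts to the metric on it. Thus the dual metric is the image of an element of $(\Sym^2\frg)^G$.

For an invariant tensor $\tau\in(\Sym^2\frs)^S$, let $\tau_\frp$ be its projection to $\Sym^2\frp$. It is fixed by $W$. The operator it defines on $V^K$ is a linear combination of the Casimir operators of the simple factors of $S$, hence a scalar.

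\begin{lemma}\label{L:natred}
A naturally reductive space has a reduced presentation, with $\dim S$ bounded as in Proposition \ref{P:existence}, in which $\eta=0$ and $A\in\tau_\frp+\Sym^2\fra$. Here $\tau\in(\Sym^2\frs)^S$, and $\fra\subset\frw$ is an abelian subalgebra fixed pointwise by $\rho(\Gamma)$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{P:existence} to Kostant's group, and write $\frg=\frs\oplus\frz$. The dual metric is the image of $\tau+q$, with $\tau\in(\Sym^2\frs)^S$ and $q\in\Sym^2\frz$. The elements of $\frz$ define commuting $(S\times\bbR^b)$-invariant vector fields on $M$. These are given by commuting elements of $\frw\oplus\bbR^b$ fixed by $\rho(\Gamma)$. Let $\fra$ be the space of their components in $\frw$.

The dual metric then lies in $\tau_\frp+\Sym^2(\fra\oplus\bbR^b)$. Completing the square gives $\eta\in\fra^b$ and $A\in\tau_\frp+\Sym^2\fra$. Both are fixed by $\exp\fra$, so we may twist by $-\eta$. The new $\rho(\Gamma)$ still fixes $\fra$ pointwise. Finally, change the basis of $\Gamma$ so that \eqref{Eq:reduced} holds.
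\end{proof}

\begin{proof}[Proof of Theorem \ref{T:finite}]
Suppose $M_k$ are pairwise non-isometric naturally reductive spaces with spectrum $\Sigma$. Apply Proposition \ref{P:main} to the presentations given by Lemma \ref{L:natred}. Then apply Proposition \ref{P:fix rho}, taking for $C_k$ the closure of $\rho_k(\Gamma)\exp\fra_k$. We obtain a subsequence $(G/H,g_k)$ with $g_k\to g$. The duals of all $g_k$ lie in the fixed vector space
\[\mathcal L=\{\tau_\frp\mid\tau\in(\Sym^2\frs)^S\}+\Sym^2(\Lie C\oplus\bbR^b).\]

Since $C$ is abelian, the operators defined by the elements of $\mathcal L$ commute with one another. So they can be diagonalized simultaneously on each $U^H$, and their eigenvalues are linear functionals on $\mathcal L$, as in \cite{GS}. An operator determines its symbol, so finitely many of these functionals span the dual of $\mathcal L$. Their values at $g_k$ converge and lie in $\Sigma$, and hence are eventually constant. Therefore $g_k=g$ for all large $k$, which is a contradiction.

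Normal homogeneous spaces are naturally reductive, so the last assertion follows.
\end{proof}

\begin{remark}
By the examples of \cite{Schueth} and \cite{Proctor}, the second alternative in Theorem \ref{T:structure} does occur, and Theorem \ref{T:finite} does not extend to all homogeneous metrics. By \cite{Sutton} and \cite{AYY}, the finite set in Theorem \ref{T:finite} can have more than one element.
\end{remark}

\end{document}
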